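\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Dbar}{\overline{\mathbb D}}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\dd}{\mathrm d}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A smooth Jordan curve bounding a continuum of minimal disks}
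\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth Jordan curve in $\R^3$ which bounds a continuous one-parameter family of minimal disks. The disks are stable, and they are immersed except at one boundary branch point, which slides along the curve. The total curvature of the curve can be taken arbitrarily close to $6\pi$, the threshold in the finiteness theorems of Nitsche and Beeson. We also prove that the constant $4\pi$ in Nitsche's uniqueness theorem is sharp, even among embedded disks.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
This paper concerns the number of solutions of Plateau's problem. Let $\D$ be the open unit disk. A \emph{minimal disk} bounded by a Jordan curve $\Gamma$ in $\R^3$ is a continuous map $X:\Dbar\to\R^3$ which is harmonic and weakly conformal in $\D$ and maps $\partial\D$ homeomorphically onto $\Gamma$. Disks that differ by a reparametrization are identified. \emph{Smooth} curves are regular and of class $C^\infty$, and $K_\Gamma$ denotes the total curvature of $\Gamma$.

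Nitsche \cite{Nit73} proved that $\Gamma$ bounds only one minimal disk when $K_\Gamma\le4\pi$. Alvarez--Lefeuvre--Lowe--Smith \cite{ALLS} recently obtained a version of this theorem in pinched negative curvature. Above $4\pi$, the known results give finiteness. A real analytic Jordan curve with $K_\Gamma\le6\pi$ bounds finitely many minimal disks, by Nitsche \cite{Nit78} and Beeson \cite{Bee85}. Every real analytic Jordan curve bounds finitely many disks of least area, by Tomi \cite{Tom73}. A generic smooth curve bounds finitely many minimal disks, by B\"ohme--Tromba \cite{BT81}.

These results leave open a question which goes back to the Morse theory of Plateau's problem (see \cite{Cou50,Nit89}): \emph{can a Jordan curve in $\R^3$ bound a continuous family of minimal disks?} The classical examples with many solutions are of two kinds. L\'evy and Courant described a rectifiable, non-smooth curve with uncountably many solutions \cite{Cou50,Whi94}. These arise from independent binary choices, and not from a deformation. Morgan \cite{Mor76,Mor81} and Gulliver--Hildebrandt \cite{GH86} found continuous families by rotating a surface whose boundary is rotationally invariant. This requires a fourth dimension or several boundary circles. We show that the answer to the question is yes, even for smooth curves.

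\subsection{Main results}
Write $\T:=\R/2\pi\mathbb Z$.

\begin{theoremABC}\label{thm:A}
For every $\epsilon>0$ there exist a smooth Jordan curve $\Gamma:\T\to\R^3$ with
\[
K_\Gamma<6\pi+\epsilon\ ,
\]
an open interval $I$, and a $C^1$ family $(X_s)_{s\in I}$ of minimal disks bounded by $\Gamma$ such that, for every $s\in I$,
\begin{enumerate}
\item $X_s$ is a stable immersion of $\Dbar\setminus\{1\}$;
\item $X_s$ has a branch point of order $2$ at $1$, and $X_s(1)=\Gamma(s)$; and
\item the normal component of $\partial_sX_s$ vanishes nowhere in $\D$.
\end{enumerate}
\end{theoremABC}

\begin{remark}
By (2) the disks are pairwise distinct, and by (3) their images sweep out a set with non-empty interior. They have no interior branch points, and each is smooth up to the boundary by \cite{Hil69}.
\end{remark}

\begin{remark}
For families of branched disks, the constant $6\pi$ cannot be lowered. A non-zero normal velocity is a Jacobi field vanishing on the boundary, so the Gauss image has area at least $2\pi$ \cite{BdC76}. In the Gauss--Bonnet formula, a branch point contributes at least $2\pi$ and the Euler characteristic another $2\pi$. Hence $K_\Gamma\ge6\pi$.
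\end{remark}

The disks from which our construction starts also settle the sharpness of Nitsche's uniqueness theorem.

\begin{theoremABC}\label{thm:B}
For every $\epsilon>0$ there exists a real analytic Jordan curve $\Gamma$ in $\R^3$ with $K_\Gamma<4\pi+\epsilon$ which bounds two distinct smoothly embedded minimal disks.
\end{theoremABC}

\begin{remark}
B\"ohme \cite{Boh82} announced curves with $K_\Gamma\le4\pi+\epsilon$ bounding arbitrarily many minimal disks. As is pointed out in \cite{ALLS}, no proof appeared and those disks may be branched, while Nitsche's embedded examples \cite{Nit68} have total curvature about $4.24\pi$ or more.
\end{remark}

\subsection{Sliding branch points}
To obtain a family of solutions we must make an entire function of the parameter vanish by adjusting $\Gamma$. For disks that are immersed up to the boundary, this function depends on $\Gamma$ through a smoothing operator, and implicit function theorems are of no use. A boundary branch point changes this. When the branch point lies at $\Gamma(s)$, the disk is sensitive to the fine structure of $\Gamma$ near $s$. We show that the existence of a sliding family amounts to two equations on $\Gamma$, and that their linearization is an elliptic system involving operators of orders $1/3$ and $2/3$. We solve the equations first to infinite order at one point, and then exactly by the Nash--Moser theorem.

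Treating disks of a fixed branching type as a manifold is an idea of B\"ohme--Tromba \cite{BT81}. The use of the Nash--Moser theorem to preserve a whole family of critical points follows the work of Guillemin \cite{Gui76} and Ambrozio--Marques--Neves \cite{AMN} on Zoll metrics. Our method needs both the branch point and the flexibility of smooth functions, and it does not answer the following question.

\begin{question}
Can a Jordan curve bound a continuous family of minimal disks if the curve is real analytic, or if the disks are immersed up to the boundary?
\end{question}

\section{Geometric preliminaries}

\subsection{The Weierstrass representation}
We write $z=re^{iy}$ and identify $\partial\D$ with $\T$ by means of $y$. Given holomorphic functions $\omega$ and $g$ on $\D$ which are $C^2$ up to the boundary, and given $c\in\R^3$, put
\begin{equation}\label{eq:W}
X(z):=c+\Re\int_1^z\omega\,N(g)\,\dd z\ ,\qquad N(g):=\bigl(1-g^2,\ i(1+g^2),\ -2g\bigr)\ .
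\end{equation}
This map is harmonic and weakly conformal, and its branch points are the zeros of $\omega$. Its unit normal is
\[
\nu=\frac{(2\Re g,\ 2\Im g,\ 1-|g|^2)}{1+|g|^2}\ .
\]
On the unit circle, $X_r$ and $X_y$ are orthogonal and have equal length, and the same holds for $\nu_r$ and $\nu_y$. Since the second fundamental form is symmetric and trace-free,
\begin{equation}\label{eq:II}
\nu_r\cdot X_y=\nu_y\cdot X_r\qquad\text{and}\qquad \nu_r\cdot X_r=-\nu_y\cdot X_y\ .
\end{equation}

\subsection{Jacobi fields}
Suppose that $X$ depends on a parameter, and let a dot denote the derivative at fixed $z$. Then $u:=\dot X\cdot\nu$ is a \emph{Jacobi field}, that is,
\[
\Delta u+Qu=0\ ,\qquad Q:=|\nabla\nu|^2\ .
\]
When $\nu$ is a diffeomorphism onto a domain $\Omega\subset\mathbb S^2$, this equation reads $(\Delta_{\mathbb S^2}+2)u=0$. In that case $X$ is stable exactly when the first Dirichlet eigenvalue of $\Omega$ is at least $2$.

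\subsection{Disks whose Gauss image is a hemisphere}\label{ss:hemi}
Let $g(z)=z$. The first eigenvalue is then $2$, with eigenfunction $\nu_3$. On the unit circle we have $\nu=(\cos y,\sin y,0)$ and $\nu_r=-\e_3$.

\begin{lemma}\label{lem:hemi}
Let $u\in C^2(\Dbar)$ be a Jacobi field with boundary values $f$. Then $\int f\,\dd y=0$, and $u_r-\Lambda f$ is constant on $\partial\D$, where $\Lambda$ multiplies the $k$-th Fourier coefficient by $|k|-|k|^{-1}$ for $k\ne0$. If $f=0$, then $u$ is a multiple of $\nu_3$.
\end{lemma}

\begin{proof}
Separate variables. The solutions which are regular at the origin are the multiples of $r^{|k|}(|k|+\nu_3)e^{iky}$. On the circle, this function equals $|k|e^{iky}$ and has radial derivative $(k^2-1)e^{iky}$.
\end{proof}

Put $\bt(y):=(-\sin y,\cos y,0)$ and $W:=z^2\omega$. On the circle $N(z)=2z(i\bt-\e_3)$, so that
\begin{equation}\label{eq:Xy}
X_y=-2(\Re W)\,\bt+2(\Im W)\,\e_3\ .
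\end{equation}
Let $m\in\{2,3\}$, and let $\vartheta$ be a smooth function with $\vartheta(y+2\pi)=\vartheta(y)+2\pi m$. Let $U$ be a holomorphic function on $\D$ whose imaginary part has boundary values $\vartheta-my$. We define
\begin{equation}\label{eq:omega}
\omega:=\tfrac i2\,e^U\quad\text{if }m=2\ ,\qquad \omega:=-\tfrac i4\,(z-1)^2e^U\quad\text{if }m=3\ .
\end{equation}
On the circle, $2W=i\varrho\,e^{i\vartheta}$, where $\varrho=e^{\Re U}$ in the first case and $\varrho=(1-\cos y)e^{\Re U}$ in the second. Therefore
\begin{equation}\label{eq:tangent}
X_y=\varrho\,(\sin\vartheta\ \bt+\cos\vartheta\ \e_3)\ .
\end{equation}
The total curvature of the boundary is $\int(\vartheta'^2+\sin^2\vartheta)^{1/2}\dd y$. If $\vartheta$ is non-decreasing, this is at most
\begin{equation}\label{eq:TC}
2\pi m+\int_\T|\sin\vartheta|\,\dd y\ .
\end{equation}

\section{Minimal disks with a prescribed boundary branch point}

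\subsection{The model disk}

\begin{lemma}\label{lem:model}
Let $m=3$ and $\epsilon>0$. There exists an odd function $\vartheta$, vanishing on an interval $I_0=[-y_0,y_0]$, such that the disk defined by \eqref{eq:omega} is bounded by a smooth Jordan curve of total curvature less than $6\pi+\epsilon$.
\end{lemma}

\begin{proof}
Start from a non-decreasing odd $\vartheta$ which vanishes on some $I_0$ and satisfies $\int|\sin\vartheta|<\epsilon$. The unit tangent in \eqref{eq:tangent} is constant on $I_0$, and $\varrho>0$ away from $0$. The boundary is thus a smooth closed curve, and \eqref{eq:TC} bounds its total curvature. It remains to remove its double points.

Let $\mathcal H$ be the conjugate function operator. Let $\mathcal Q$ be the Fr\'echet space of smooth odd real functions $q$ which vanish on $I_0$, and for which the holomorphic extension of $q+i\mathcal Hq$ vanishes to second order at $z=0$ and at $z=1$. These last conditions say that $q$ is orthogonal to finitely many functions, each smooth away from $y=0$. For small $q\in\mathcal Q$, adding $q+i\mathcal Hq$ to $W$ produces data of the same form. The new $\vartheta$ is odd and vanishes on $I_0$, and the total curvature changes little.

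By \eqref{eq:Xy}, the vector $X(e^{iy_2})-X(e^{iy_1})$ is an affine function of $q$. The scalar product of its linear part with $a\in\R^3$ is $-2\int qk\,\dd y$, where
\[
k=(a\cdot\bt)\,\mathbf 1_{[y_1,y_2]}+a_3\,\mathcal H\mathbf 1_{[y_1,y_2]}\ .
\]
If this integral vanishes for all $q\in\mathcal Q$, then the odd part of $k$ is smooth outside $I_0$. Suppose that $y_2\notin I_0\cup\{\pi\}$. If $y_1\ne\pm y_2$, it follows that $k$ is smooth near $y_2$. The logarithmic singularity of the second term forces $a_3=0$. The function $a\cdot\bt$ must then vanish to infinite order at $y_2$, so that $a=0$. If $y_1=-y_2$ and $a_2=0$, then $k$ is odd, and the same argument gives $a=0$. The linear part therefore has rank $3$ on the $2$-dimensional set of pairs of the first kind, and rank at least $2$ on the $1$-dimensional set of pairs of the second kind. By the theorems of Sard and Baire, for generic $q$ no such pair is a double point.

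Finally, $X$ maps $I_0$ injectively onto a vertical segment through $X(1)$. Since $\vartheta$ is odd, $i\omega>0$ on $(-1,1)$, so that $X(-1)-X(1)$ is a non-zero multiple of $\e_2$. Hence $X$ is injective on $I_0\cup\{\pi\}$ as well.
\end{proof}

We fix such a disk $X_0$, scaled so that its boundary has length $2\pi$, and call it the \emph{model}. Put
\[
\eta(x):=\int_0^x\varrho\ .
\]
This is a smooth odd homeomorphism of $\T$, its only critical point is $0$, and $\eta(x)=\eta_0x^3+O(x^5)$ with $\eta_0>0$. We have $X_0(e^{ix})=\Gamma_0(\eta(x))$, where $\Gamma_0$ is the arc-length parametrization of the boundary.

\subsection{Perturbing the model}
A nearby curve need not bound a disk with a branch point at a given place. We restore solvability by allowing a two-parameter modification of the curve.

Away from $0$, the functional $f\mapsto(\Lambda f)'(0)$ is given by a kernel which is real analytic and unbounded, hence constant on no interval. We can therefore choose smooth functions $f_1,f_2$, supported outside $I_0$, with
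\begin{equation}\label{eq:f12}
\textstyle\int f_1=1\ ,\quad(\Lambda f_1)'(0)=0\ ,\quad\int f_2=0\ ,\quad(\Lambda f_2)'(0)=-1\ .
\end{equation}
Define smooth maps $V_1,V_2:\T\to\R^3$ by $V_j\circ\eta=f_j\nu$, where $\nu$ is the normal of the model. For $\lambda\in\R^2$, write $\lambda V:=\lambda_1V_1+\lambda_2V_2$.

\begin{lemma}\label{lem:inj}
Let $u$ be a Jacobi field of the model with boundary values $l_1f_1+l_2f_2$. If $u_r(1)=u_{ry}(1)=0$, then $l_1=l_2=0$ and $u=0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:hemi} and \eqref{eq:f12}. The boundary values have zero mean, so $l_1=0$. Next, $u_{ry}(1)=-l_2$, so $l_2=0$. Thus $u$ is a multiple of $\nu_3$, and $u_r(1)=0$ gives $u=0$.
\end{proof}

Throughout, $\alpha:=9/10$. Let $\widetilde E$ be the Banach space of maps $\gamma:\T\to\R^3$ such that $\gamma'=\eta'\tau$ with $\tau\in C^{3,\alpha}$, with norm $|\gamma(0)|+\|\tau\|_{C^{3,\alpha}}$. Let $E$ be the closed subspace on which $\tau'(0)=\tau''(0)=0$. If $v:\T\to\R^3$ is smooth, then $v\circ\eta\in E$. Put $\gamma_0:=\Gamma_0\circ\eta$.

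\begin{proposition}\label{prop:IFT}
There is a ball $\B\subset E$ centred at $\gamma_0$ with the following property. To each $\gamma\in\B$ there correspond $\lambda\in\R^2$, a diffeomorphism $\varphi$ of $\T$ fixing $0$, and a map $X$ of the form \eqref{eq:W} with $\omega=(z-1)^2w$, such that
\begin{equation}\label{eq:aux}
X\circ\zeta=\gamma+\lambda V\circ\eta\ ,\qquad\text{where }\zeta:=e^{i\varphi}\ .
\end{equation}
The quantities $\lambda\in\R^2$, $\varphi\in C^{4,\alpha}$ and $w\circ\zeta,\ g\circ\zeta\in C^{3,\alpha}$ are real analytic functions of $\gamma$, unchanged when a constant is added to $\gamma$. At $\gamma_0$ we have $\lambda=0$, $\varphi=\mathrm{id}$ and $X=X_0$.
\end{proposition}

Before the proof, we record the linearization of \eqref{eq:aux}. We regard boundary quantities as functions of either $x$ or $y=\varphi(x)$, and a prime denotes $\dd/\dd x$. Consider a variation with $\dot\gamma(0)=0$. Then $\dot c=0$, so that $\dot X=O(|z-1|^3)$ and $\nabla\dot X=O(|z-1|^2)$. On the boundary,
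\begin{equation}\label{eq:deltagamma}
\dot X+\dot\varphi\,X_y=\dot\gamma+\dot\lambda V\circ\eta=:\delta\gamma\ .
\end{equation}
The Jacobi field $u=\dot X\cdot\nu$ therefore satisfies
\begin{equation}\label{eq:lin}
u|_{\partial\D}=\delta\gamma\cdot\nu\qquad\text{and}\qquad u_r(1)=u_{ry}(1)=0\ .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:IFT}]
Let $H\subset C^{3,\alpha}(\T,\mathbb C)$ be the space of boundary values of holomorphic functions. For $p\in H$, put
\[
C_\zeta p(z):=\frac1{2\pi i}\int_\T\frac{p(x)\,\zeta'(x)}{\zeta(x)-z}\,\dd x\ .
\]
The boundary trace $(C_\zeta p)\circ\zeta\in C^{3,\alpha}$ is an analytic function of $(\zeta,p)\in C^{4,\alpha}\times C^{3,\alpha}$ \cite{LP99}. Given $c\in\R^3$, $p,q\in H$, $\lambda\in\R^2$, and $\varphi\in C^{4,\alpha}$ close to the identity with $\varphi(0)=0$, define $X$ by \eqref{eq:W} with $w:=C_\zeta p$ and $g:=z\,C_\zeta q$. Put
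\[
\Phi(c,\varphi,p,q,\lambda):=X\circ\zeta-\lambda V\circ\eta\ .
\]
The quotient $(\zeta-1)^2/\eta'\in C^{3,\alpha}$ is analytic in $\varphi$, so $\Phi$ is an analytic map into $\widetilde E$. By the inverse function theorem, it suffices to show that $D\Phi$ is invertible at the model. There $\dot w-\dot p$ and $\dot g/z-\dot q$ are bounded linear functions of $\dot\varphi$ with values in $H$. We may thus use $\dot w\in H$ and $\dot g\in zH$ as variables.

\smallskip
\noindent\emph{Index.} Define $\tau_0,\tau_0^*$ by $\tau_0+i\tau_0^*=iz\omega N(z)/\eta'$ on the circle. Then $\gamma_0'=\eta'\tau_0$, and $(\nu,\tau_0^*,\tau_0)$ is an orthonormal frame. Let $\dot\tau:=\dot\gamma'/\eta'$, and differentiate \eqref{eq:deltagamma} in $x$. We use $(\dd N/\dd g)\cdot\nu=-2$ and discard the compact terms $\dot\varphi\,\tau_0'$ and $\dot\lambda V'\circ\eta$. This leaves
\begin{align*}
\dot\tau\cdot\nu&=\frac{4(1-\cos x)}{\eta'}\,\Re(iz^2w\,\dot g)\ ,\\
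\dot\tau\cdot\tau_0^*&=-\Im(\dot w/w)+\cdots\ ,\\
\dot\tau\cdot\tau_0&=(\eta'\dot\varphi)'/\eta'+\cdots\ ,
\end{align*}
where the dots are bounded linear functions of the variables in the preceding lines. The three diagonal operators take values in $C^{3,\alpha}(\T,\R)$. The first has index $-5$, because $k\mapsto\Re(z^3k)$ is injective on $H$ and its image consists of the functions with no Fourier modes of order at most $2$. The second is onto and has index $1$. The third is injective with image $\{f:\int\eta'f=0\}$, its inverse being $f\mapsto(\eta')^{-1}\int_0^x\eta'f$. It thus has index $-1$.

The variable $\dot\lambda$ adds $2$ to the index, and restricting the target to $\{\int\eta'\dot\tau=0\}$ adds $3$. The variable $\dot c$ accounts for $\dot\gamma(0)$. Hence $D\Phi$ has index $0$.

\smallskip
\noindent\emph{Injectivity.} Suppose that $\dot\gamma=0$. By \eqref{eq:lin} and Lemma \ref{lem:inj}, $\dot\lambda=0$ and $u=0$. Thus $\dot X=\dd X(Z)$ for a vector field $Z$ on $\Dbar\setminus\{1\}$, and consequently $\dot\nu=\dd\nu(Z)$. As $g=z$, this means that $Z=\dot g$. By \eqref{eq:deltagamma}, $\dot g/z=-i\dot\varphi$ on the circle. A holomorphic function with imaginary boundary values is constant, and $\dot\varphi(0)=0$. Hence $\dot g$, $\dot\varphi$, $\dot X$ and $\dot w$ all vanish.
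\end{proof}

\subsection{The obstruction map}
We shall shrink $\B$ finitely many times without comment. In particular, we assume that $w$ has no zeros in $\Dbar$, and that $\nu$ is a diffeomorphism from $\Dbar$ onto a closed domain $\Omega\subset\mathbb S^2$. Let $\mu$ be the first Dirichlet eigenvalue of $\Omega$. Let $\psi>0$ be the eigenfunction of unit $L^2(\Omega)$ norm, regarded as a function on $\Dbar$. We define the \emph{obstruction map} by
\[
\F:\B\to\R^2\ ,\qquad\F(\gamma):=(\mu-2,\ \lambda_2)\ .
\]
Transplanting the eigenvalue problem to $\D$ by the harmonic extension of $g\circ\zeta$, we obtain a problem whose coefficients are analytic in $\gamma$. Since $\mu$ is simple, $\F$ is real analytic. By Cauchy's estimates, we may assume that each of its derivatives is bounded on $\B$. Note that $\F(\gamma_0)=0$.

\section{Linearization of the obstruction map}

In this section $\gamma\in\B$ is arbitrary, $\tau:=(X\circ\zeta)'/\eta'$, and all constants are uniform in $\gamma$.

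\subsection{Variation of the eigenvalue}
On the boundary, define
\[
p:=\frac{\psi_r^2}{|\nu_r|^2}\ ,\qquad G:=p\,\varphi'\,\frac{\nu_r\cdot\tau}{|\tau|^2}\ ,\qquad\beta:=\frac{\nu\cdot\tau'}{\eta'\,|\tau|^2}\ .
\]
By Schauder estimates, $p$ and $G$ are bounded in $C^2$. We have $G(0)\ne0$, since this holds for the model. Since $\tau'(0)=\tau''(0)=0$, the function $\beta$ is bounded in $C^\alpha$.

\begin{lemma}\label{lem:mu}
With $\delta\gamma$ as in \eqref{eq:deltagamma} and $\delta\tau:=(\delta\gamma)'/\eta'$,
\begin{equation}\label{eq:mudot}
\dot\mu=\int_\T G\,\delta\tau\cdot\nu\ \dd x+\int_\T p\,\beta\,(u_r-\delta\gamma\cdot\nu_r)\ \dd y\ .
\end{equation}
\end{lemma}

\begin{proof}
The velocity of $\partial\Omega$ is $\delta\nu:=\dot\nu+\dot\varphi\,\nu_y$. Hadamard's formula gives $\dot\mu=-\int p\ \delta\nu\cdot\nu_r\,\dd y$. Differentiating $\tau\cdot\nu=0$ and $X_r\cdot\nu=0$, and using \eqref{eq:II}, we obtain
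\[
\tau\cdot\delta\nu=-\delta\tau\cdot\nu\ ,\qquad X_r\cdot\delta\nu=-\dot X_r\cdot\nu+\dot\varphi\,X_y\cdot\nu_r=\delta\gamma\cdot\nu_r-u_r\ .
\]
By \eqref{eq:II} again, $\nu_r\cdot X_r/|X_r|^2=-\nu_y\cdot X_y/|X_y|^2=\beta$ for $x\neq0$. Thus $\nu_r=|\tau|^{-2}(\nu_r\cdot\tau)\,\tau+\beta X_r$, and the formula follows.
\end{proof}

\subsection{The principal part}
For $j\in\{1,2\}$, define
\[
A_jv(s):=\int_\R\frac{v(s+\eta_0x^3)-v(s)}{x^{j+1}}\,\dd x\ .
\]
These operators are Fourier multipliers. Their symbols are
\[
a_1(\xi)=-c_1|\xi|^{1/3}\qquad\text{and}\qquad a_2(\xi)=ic_2\operatorname{sgn}(\xi)|\xi|^{2/3}\ ,
\]
with $c_1,c_2>0$. We also put $n_2:=\nu|_{x=0}$ and $n_1:=\nu'|_{x=0}$. These vectors are orthogonal, non-zero, and analytic in $\gamma$. The next result is the main point of the construction.

\begin{proposition}[Ellipticity]\label{prop:symbol}
There exist bounded real $2\times3$ matrices $M_1(\gamma)$ and $M_2(\gamma)$ such that, for every smooth $v:\T\to\R^3$,
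\[
D\F(\gamma)[v\circ\eta]=M_1A_1v(0)+M_2A_2v(0)+O\bigl(\|v\|_{C^{1/5}}\bigr)\ .
\]
Moreover $M_2n_1=0$, and the $2\times2$ matrix $M:=(M_1n_1,\ M_2n_2)$ is invertible.
\end{proposition}

\begin{proof}
We may assume that $v(0)=0$. Put $h_j:=v\cdot n_j$ and $f:=(v\circ\eta)\cdot\nu$. We write $\equiv$ for equality up to a bounded multiple of $A_1h_2(0)$ and a term $O(\|v\|_{C^{1/5}})$. Let $Pf$ be the harmonic extension of $f$, regarded as a function of $y$, and let $|D|f$ be its radial derivative on the circle.

\smallskip
\noindent\emph{Step 1: reduction to harmonic functions.} Consider the operator
\begin{gather*}
T:C^{2,1/5}(\Dbar)\times\R^2\to C^{1/5}(\Dbar)\times C^{2,1/5}(\T)\times\R\times\R\ ,\\
T(\tilde u,l):=\bigl(\Delta\tilde u+Q\tilde u,\ \ \tilde u|_{\partial\D}-(lV\circ\eta)\cdot\nu,\ \ \tilde u_r(1),\ \ \tilde u_{ry}(1)\bigr)\ .
\end{gather*}
It has index $0$ and depends continuously on $\gamma$. At the model it is injective, by Lemma \ref{lem:inj}. It is thus uniformly invertible on $\B$. By \eqref{eq:lin},
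\[
T(u-Pf,\ \dot\lambda)=-\bigl(Q\,Pf,\ 0,\ |D|f(0),\ \partial_y|D|f(0)\bigr)\ .
\]
Hence, for bounded vectors $Y_0$ and $Y_1$ independent of $v$,
\begin{equation}\label{eq:Y}
(u-Pf,\ \dot\lambda)=|D|f(0)\ Y_0+\partial_y|D|f(0)\ Y_1+O\bigl(\|v\|_{C^{1/5}}\bigr)\ .
\end{equation}
By \eqref{eq:f12}, the last component of $Y_1$ equals $1$ at the model. It is therefore non-zero on $\B$.

\smallskip
\noindent\emph{Step 2: three singular integrals.} We have $|v(\eta(x))|\le C\|v\|_{C^{1/5}}|x|^{3/5}$. So the integral of $v\circ\eta$ against any kernel of size $O(|x|^{-1})$ is $O(\|v\|_{C^{1/5}})$. The substitution $\eta(x)=\eta_0\tilde x^3$, for which $\tilde x=x+O(x^3)$, then shows that
\[
\int_{-\pi}^\pi v(\eta(x))\,x^{-j-1}\,\dd x=A_jv(0)+O\bigl(\|v\|_{C^{1/5}}\bigr)\ .
\]
Since $f=O(y^3)$,
\[
|D|f(0)=-\frac1{4\pi}\int_\T\frac{f\,\dd y}{\sin^2(y/2)}\ ,\qquad\partial_y|D|f(0)=-\frac1{4\pi}\int_\T\frac{f\,\cos(y/2)\,\dd y}{\sin^3(y/2)}\ .
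\]
Substituting $y=\varphi(x)$ and $\nu=n_2+xn_1+O(x^2)$, we obtain
\begin{equation}\label{eq:first}
|D|f(0)\equiv0\ ,\qquad\partial_y|D|f(0)\equiv-\frac2{\pi\varphi'(0)^2}\,\bigl(A_1h_1+A_2h_2\bigr)(0)\ .
\end{equation}
Next,
\[
-\Bigl(\frac{G\nu}{\eta'}\Bigr)'=\frac{2G(0)\,n_2}{3\eta_0\,x^3}+\frac{G(0)\,n_1+G'(0)\,n_2}{3\eta_0\,x^2}+O(|x|^{-1})\ .
\]
Integration by parts therefore yields
\begin{equation}\label{eq:second}
\int_\T G\,\frac{(v\circ\eta)'}{\eta'}\cdot\nu\ \dd x\equiv\frac{G(0)}{3\eta_0}\,\bigl(A_1h_1+2A_2h_2\bigr)(0)\ .
\end{equation}

\smallskip
\noindent\emph{Step 3: conclusion.} In \eqref{eq:mudot}, write $u_r=|D|f+(u-Pf)_r$. We have
\[
\Bigl|\int p\beta\,|D|f\,\dd y\Bigr|\le C\|p\beta\|_{H^{17/20}}\|f\|_{H^{3/20}}\le C\|v\|_{C^{1/5}}\ ,
\]
and the term $\int p\beta\,(v\circ\eta)\cdot\nu_r\,\dd y$ satisfies the same bound. What remains of \eqref{eq:mudot} is the integral \eqref{eq:second} and a bounded linear function of $(u-Pf,\dot\lambda)$. By \eqref{eq:Y} and \eqref{eq:first},
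\begin{align*}
\dot\mu&\equiv k_1\,(A_1h_1+2A_2h_2)(0)+k_3\,(A_1h_1+A_2h_2)(0)\ ,\\
\dot\lambda_2&\equiv k_2\,(A_1h_1+A_2h_2)(0)\ ,
\end{align*}
where the coefficients are bounded and $k_1k_2\ne0$. This is an expansion of the stated form, and $M_2n_1=0$. The multiples of $A_1h_2(0)$ do not affect $M_1n_1$, so that $\det M=-|n_1|^2k_1k_2\ne0$.
\end{proof}

\subsection{Dependence on the curve}
Write $\langle\xi\rangle:=1+|\xi|$, and let $\hat v(\xi)$ denote the Fourier coefficients of $v$.

\begin{lemma}\label{lem:smooth}
The matrices $M_1$ and $M_2$ are smooth on $\B$, with bounded derivatives of every order. Furthermore,
\begin{equation}\label{eq:DF}
D\F(\gamma)[v\circ\eta]=M_1A_1v(0)+M_2A_2v(0)+\sum_{\xi\in\mathbb Z}\mathsf r(\gamma,\xi)\,\hat v(\xi)\ ,
\end{equation}
where $\|\mathsf r(\cdot,\xi)\|_{C^n(\B)}\le C_n\langle\xi\rangle^{1/4}$ for every $n$.
\end{lemma}

\begin{proof}
Let $\mathsf a(\gamma,\xi)$ be the matrix of the map $v_0\mapsto D\F(\gamma)[e^{i\xi\eta}v_0]$ on $\mathbb C^3$, and put $\mathsf r:=\mathsf a-M_1a_1-M_2a_2$. Then \eqref{eq:DF} holds, and $|\mathsf r|\le C\langle\xi\rangle^{1/5}$ by Proposition \ref{prop:symbol}. The derivatives of $\F$ are bounded, so $\|\mathsf a(\cdot,\xi)\|_{C^N}\le C_N\langle\xi\rangle^5$ for every $N$.

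The Landau--Kolmogorov inequality, applied along segments, gives
\[
\|\phi\|_{C^n(\B')}\le C\,\|\phi\|_{C^0(\B)}^{1-n/N}\,\|\phi\|_{C^N(\B)}^{n/N}\ ,
\]
where $\B'$ is the concentric ball of half the radius. Since $a_1$ is even and $a_2$ is odd, the functions
\[
\frac{\mathsf a(\gamma,2^k)-(-1)^j\,\mathsf a(\gamma,-2^k)}{2\,a_j(2^k)}
\]
converge uniformly to $M_j$ at a geometric rate as $k\to\infty$. Their $C^N$ norms are $O(2^{5k})$. Applying the inequality to successive differences, with $N$ large, we see that they converge in every $C^n$. This proves the first assertion. It follows that $\|\mathsf r(\cdot,\xi)\|_{C^N}\le C_N\langle\xi\rangle^5$, and a second application of the inequality proves the bound on $\mathsf r$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

\subsection{Sliding the branch point}
Choose $a>0$ and a smooth function $\chi$, supported in $\eta(I_0)$ and equal to $1$ on $[-2a,2a]$. For small $s$, the map $\phi_s(\sigma):=\sigma+s\chi(\sigma)$ is a diffeomorphism of $\T$, and $V_j\circ\phi_s=V_j$. Let $\mathcal V$ be the space of smooth maps $v:\T\to\R^3$ supported in $[-a,a]$. For $v\in\mathcal V$ and small $s$, put
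\[
\gamma[v,s]:=(\Gamma_0+v)\circ\phi_s\circ\eta=\Gamma_0\circ\phi_s\circ\eta+v(s+\eta)\ .
\]
Whenever this curve lies in $\B$, define
\[
P_v(s):=\F(\gamma[v,s])\ .
\]

\begin{lemma}\label{lem:family}
Suppose that $P_v$ vanishes on an open interval $I\ni0$. Then $\lambda_1(\gamma[v,s])$ is constant on $I$. If $\Gamma:=\Gamma_0+v+\lambda_1V_1$ is a smooth Jordan curve, then the maps $X_s$ associated with $\gamma[v,s]$ are minimal disks bounded by $\Gamma$, and they satisfy (1)--(3) of Theorem \ref{thm:A}.
\end{lemma}

\begin{proof}
Since $\lambda_2=0$, the boundary of $X_s$ is $(\Gamma_0+v+\lambda_1(s)V_1)\circ\phi_s\circ\eta$. Reparametrization contributes only a tangential velocity, so the Jacobi field $u=\partial_sX_s\cdot\nu$ has boundary values $\partial_s\lambda_1\,(V_1\circ\eta)\cdot\nu$. Since $\mu=2$, the function $\psi$ is also a Jacobi field. Green's formula gives
\[
\partial_s\lambda_1\int_\T(V_1\circ\eta)\cdot\nu\ \psi_r\,\dd y=0\ .
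\]
At the model, the integral is a non-zero multiple of $\int f_1=1$. It is therefore non-zero on $\B$, and $\lambda_1$ is constant.

All the $X_s$ are thus bounded by $\Gamma$. Properties (1) and (2) hold because $\mu=2$ and $w$ has no zeros. The function $u$ vanishes on the boundary, so it is a multiple of $\psi$. Finally $\partial_sX_s=\Gamma'(s)+O(|z-1|^3)$, whence $u_r(1)=\Gamma'(s)\cdot\nu_r(1)$. This is non-zero because $G(0)\neq0$, which proves (3).
\end{proof}

\begin{lemma}\label{lem:start}
For $v=0$ we have $P_0(s)=O(s^2)$.
\end{lemma}

\begin{proof}
We know that $P_0(0)=0$. Since $\Gamma_0'=\e_3$ on the support of $\chi$, the variation of $\gamma[0,s]$ at $s=0$ is, after subtracting a constant, $\dot\gamma=(\chi\circ\eta-1)\,\e_3$. On the boundary of the model $\e_3\cdot\nu=0$, so \eqref{eq:lin} and Lemma \ref{lem:inj} give $u=0$ and $\dot\lambda=0$. In \eqref{eq:mudot} the first integral vanishes, $p$ is constant, and $\beta=-\sin\vartheta/\eta'$ vanishes on $I_0$. Hence $\dot\mu=-p\int\beta\,\dd y$, which is zero because $\beta$ is odd.
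\end{proof}

\subsection{Solving to infinite order}

\begin{proposition}\label{prop:formal}
There exists $v_*\in\mathcal V$, with $\|v_*\|_{C^2}+\|v_*\circ\eta\|_E$ as small as we wish, such that $P_{v_*}$ vanishes to infinite order at $s=0$.
\end{proposition}

\begin{proof}
Suppose that $\gamma:=\gamma[v,0]\in\B$ and that $P_v(s)=O(s^k)$ for some $k\ge2$. We shall find $b\in\mathcal V$, with $\|b\|_{C^k}+\|b\circ\eta\|_E$ arbitrarily small, such that $P_{v+b}(s)=O(s^{k+1})$. Starting from Lemma \ref{lem:start}, we can then add up these corrections in a series converging in $C^\infty$, and this proves the proposition.

For $B\in C_c^\infty((1,2))$, the number $A_jB^{(l)}(0)$ is a non-zero multiple of $\int B(\sigma)\,\sigma^{-1-l-j/3}\,\dd\sigma$. These powers of $\sigma$ are linearly independent. Given real numbers $t=(t_{j,l})$, with $j\in\{1,2\}$ and $0\le l\le k$, we can thus choose $B_1,B_2\in C_c^\infty((1,2))$, depending linearly on $t$, such that
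\[
A_jB_j^{(l)}(0)=t_{j,l}\qquad\text{and}\qquad A_{3-j}B_j^{(l)}(0)=0\ .
\]
For small $\delta>0$, let $b$ be the periodic extension of
\[
\sum_{j=1}^2\delta^{k+j/3}\,B_j(\sigma/\delta)\,n_j(\gamma)\ .
\]
For bounded $t$ we have $\|b\|_{C^k}=O(\delta^{1/3})$ and, for $l\le k$,
\begin{gather}
A_jb^{(l)}(0)=\delta^{k-l}\bigl(t_{j,l}\,n_j+O(\delta)\bigr)\ ,\qquad\sum_\xi\langle\xi\rangle^{1/4}\bigl|\widehat{b^{(l)}}(\xi)\bigr|=O(\delta^{k-l+1/12})\ ,\label{eq:weak}\\
\|b^{(l)}\circ\eta\|_E=O(\delta^{1/30-l})\ .\label{eq:strong}
\end{gather}
To check \eqref{eq:strong}, note that $b\circ\eta$ is supported where $x$ is comparable to $\delta^{1/3}$, so that each derivative in $x$ costs a factor $\delta^{-1/3}$. The exponent obtained is $k+\frac13-l-1-\frac{3+\alpha}3=k-2+\frac1{30}-l$, and $k\ge2$.

Now differentiate the identity
\[
P_{v+b}(s)-P_v(s)=\int_0^1D\F(\gamma[v+\theta b,s])\,[\,b(s+\eta)\,]\ \dd\theta
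\]
$l$ times at $s=0$, where $l\le k$. We use \eqref{eq:DF} and its derivatives with respect to $\gamma$. Consider a term in which $l_0<l$ derivatives fall on $b(s+\eta)$. By \eqref{eq:weak}, this factor contributes $O(\delta^{k-l_0})$. Each remaining factor is a derivative $\partial_s^i\gamma[v+\theta b,s]$ with $i\ge1$, and by \eqref{eq:strong} it contributes $O(\delta^{1/30-i})$. The term is therefore $O(\delta^{k-l+1/30})$. In the term with $l_0=l$, we may replace $\gamma[v+\theta b,0]$ by $\gamma$ with an error of the same size. Hence
\[
\delta^{l-k}\,\partial_s^lP_{v+b}(0)=\delta^{l-k}\,\partial_s^lP_v(0)+M(\gamma)\begin{pmatrix}t_{1,l}\\t_{2,l}\end{pmatrix}+O(\delta^{1/30})\ .
\]
The first term on the right vanishes for $l<k$, and is independent of $\delta$ for $l=k$. As $\delta\to0$, the left-hand sides, regarded together as a continuous function of $t$, thus converge locally uniformly to an invertible affine map. By Brouwer's theorem, they vanish simultaneously at some $t$ which stays bounded as $\delta\to0$.
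\end{proof}

\subsection{Solving exactly}
We use the following form of the Nash--Moser theorem, and refer to \cite{Ham82} for the terminology.

\begin{theorem}[{\cite[Theorem III.1.1.3]{Ham82}}]\label{thm:NM}
Let $\mathcal P$ be a smooth tame map from an open subset of a tame Fr\'echet space into a tame Fr\'echet space. If $D\mathcal P$ has a smooth tame family of right inverses, then $\mathcal P$ is an open map.
\end{theorem}

Fix $v_*$ as in Proposition \ref{prop:formal}. Let $\chi_0$ be a smooth function supported in $[-a,a]$ and equal to $1$ on $[-a/2,a/2]$. For $d>0$ put $J:=[-d,d]$, and define, near $0$,
\[
\mathcal P:C^\infty(\T,\R^3)\to C^\infty(J,\R^2)\ ,\qquad\mathcal P(v):=P_{v_*+\chi_0v}\big|_J\ .
\]

\begin{proposition}\label{prop:open}
If $d$ is small enough, then $\mathcal P$ is open on a neighbourhood of $0$.
\end{proposition}

\begin{proof}
Choose a smooth function $\varsigma:\T\to\R$, with small values, such that $\varsigma(s)=s$ near $0$. We take $d$ so small that this holds on $J$. The map sending $v$ to the path $s\mapsto\gamma[v_*+\chi_0v,\varsigma(s)]$ is affine and tame with values in $C^\infty(\T,E)$. By the chain rule and interpolation, composing this path with a map on $\B$ whose derivatives are all bounded gives a smooth tame function of $v$. This applies to $\F$, so $\mathcal P$ is smooth tame. By Lemma \ref{lem:smooth}, it also applies to $M_j$, $n_j$ and $\mathsf r$, which we now regard as functions of $s\in\T$.

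Let $\mathcal S^\kappa$ be the space of matrix symbols $\mathsf b(s,\xi)$ for which all the norms
\[
\|\mathsf b\|_N:=\sup_{i\le N}\ \sup_{s,\xi}\ \langle\xi\rangle^{-\kappa}\,|\partial_s^i\mathsf b(s,\xi)|
\]
are finite. Put $\Op(\mathsf b)f(s):=\sum_\xi e^{i\xi s}\,\mathsf b(s,\xi)\hat f(\xi)$. The composition $\Op(\mathsf b)\Op(\mathsf b')$ has symbol
\[
\sum_ne^{ins}\,\mathsf b(s,\xi+n)\,\widehat{\mathsf b'}(n,\xi)\ ,
\]
where the hat denotes the Fourier coefficient in $s$. Composition is therefore a tame bilinear map $\mathcal S^\kappa\times\mathcal S^{\kappa'}\to\mathcal S^{\kappa+\kappa'}$. Since $|a_j(\xi+n)-a_j(\xi)|\le C|n|$, the same formula shows that $A_j\Op(\mathsf b)-\Op(a_j\mathsf b)$ has symbol in $\mathcal S^\kappa$ for $\mathsf b\in\mathcal S^\kappa$, again tamely.

By \eqref{eq:DF}, $D\mathcal P(v)\dot v$ is the restriction to $J$ of $L(\chi_0\dot v)$, where
\[
L:=M_1A_1+M_2A_2+\Op(\mathsf r)\ ,\qquad\mathsf r\in\mathcal S^{1/4}\ .
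\]
Let $m_1,m_2$ be the rows of $M^{-1}$. Define $\mathsf q\in\mathcal S^{-1/3}$ by $\mathsf q(s,0):=0$ and
\[
\mathsf q(s,\xi):=\frac{n_1m_1}{a_1(\xi)}+\frac{n_2m_2}{a_2(\xi)}\qquad(\xi\ne0)\ .
\]
Since $M_2n_1=0$, for $\xi\ne0$ we have
\[
(M_1a_1+M_2a_2)\,\mathsf q=\mathrm{Id}+\frac{a_1}{a_2}\,M_1n_2m_2\ .
\]
It follows that $L\,\chi_0\Op(\mathsf q)=\chi_0+R$, where the symbol of $R$ lies in $\mathcal S^{-1/12}$ and is a smooth tame function of $v$. Expanding this symbol in a Fourier series in $s$, we find a fixed $N_0$ such that, for $v$ near $0$ and all $\ell\ge0$,
\begin{equation}\label{eq:tame}
\|Rf\|_{H^{\ell+1/12}}\le C_\ell\bigl(\|f\|_{H^\ell}+\|v\|_{C^{\lceil\ell\rceil+N_0}}\|f\|_{L^2}\bigr)\ .
\end{equation}

Let $0\le\chi_1\le1$ be a smooth function equal to $1$ on $J$ and supported in $[-2d,2d]$. The space $H^{1/12}$ embeds in $L^{12/5}$. So for $d$ small, $\chi_1R$ has norm at most $1/2$ on $L^2$, uniformly for $v$ near $0$. Thus $1+\chi_1R$ is invertible on $L^2$. By \eqref{eq:tame} and interpolation, its inverse preserves $C^\infty$ and satisfies tame estimates. The inverse is then a smooth tame family, by \cite[Theorem II.3.1.1]{Ham82}.

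Finally, let $f\mapsto\tilde f$ be a tame linear extension operator from $J$ to $\T$. Put $f_1:=(1+\chi_1R)^{-1}\tilde f$ and $\dot v:=\Op(\mathsf q)f_1$. On $J$ we have $L(\chi_0\dot v)=f_1+Rf_1=f$. This is a smooth tame family of right inverses, and Theorem \ref{thm:NM} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The function $\mathcal P(0)$ vanishes to infinite order at $s=0$. Hence
\[
\bigl(1-\chi_0(s/\delta)\bigr)\,\mathcal P(0)\longrightarrow\mathcal P(0)\qquad\text{in }C^\infty(J)\text{ as }\delta\to0\ .
\]
By Proposition \ref{prop:open}, there exists $v$, arbitrarily small in $C^\infty$, such that $P_{v_*+\chi_0v}$ vanishes on an interval around $0$.

Let $\Gamma:=\Gamma_0+v_*+\chi_0v+\lambda_1V_1$, as in Lemma \ref{lem:family}. The function $\lambda$ is continuous on $\B$ and vanishes at $\gamma_0$. By taking $v_*$ and then $v$ small, we can therefore make $\Gamma$ as close to $\Gamma_0$ as we wish in the $C^2$ topology. By Lemma \ref{lem:model}, $\Gamma$ is then a smooth Jordan curve with $K_\Gamma<6\pi+\epsilon$. Lemma \ref{lem:family} provides the family $(X_s)$.
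\end{proof}

\section{Proof of Theorem \ref{thm:B}}

\begin{lemma}\label{lem:square}
For every $\epsilon>0$ there exists a minimal embedding $X$ of a neighbourhood of $\Dbar$, with $g(z)=z$, such that $X(\partial\D)$ has total curvature less than $4\pi+\epsilon$.
\end{lemma}

\begin{proof}
We use \S\ref{ss:hemi} with $m=2$. Choose a non-decreasing $\vartheta$ with $\vartheta(y+\pi/2)=\vartheta(y)+\pi$ and $\vartheta(0)=0$. We require that, on $[0,\pi/2]$, it lie strictly between $0$ and $\pi$ exactly when $|y-\pi/4|<\delta$. By \eqref{eq:TC}, the total curvature is at most $4\pi+8\delta$.

The function $\varrho$ has period $\pi/2$. By \eqref{eq:tangent}, the horizontal projection of the boundary consists of four congruent arcs whose chords form a square. The tangents of each arc make an angle of at most $2\delta$ with its chord. For small $\delta$, the projection is thus a Jordan curve. It is traversed monotonically, with four pauses during which the height is strictly monotone.

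Since $\nu_3>0$ in $\D$, the horizontal projection of $X$ is a local diffeomorphism there. By a degree argument, it maps $\D$ bijectively onto the interior of this Jordan curve. Hence $X$ embeds $\Dbar$. It remains to replace $U(z)$ by $U(\theta z)$, with $\theta<1$ close to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $r$ close to $1$, let $D_r$ be the image of $\{|z|\le r\}$ under the map of Lemma \ref{lem:square}. Let $\kappa(r)$ be the first Dirichlet eigenvalue of the Jacobi operator $-\Delta-|A|^2$ of $D_r$, where $A$ is the second fundamental form. Let $\psi^r>0$ be a normalized eigenfunction. Then $\kappa(1)=0$ and, by domain monotonicity, $\kappa(r)$ has the sign of $1-r$.

Identify $D_r$ with $\Dbar$ by scaling. Given a small real number $b$, we look for $u\in C^{2,\alpha}(\Dbar)$ and a constant $\ell$ such that the normal graph of $u$ over $D_r$ is minimal and
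\[
u|_{\partial\D}=\ell\ ,\qquad\int_\D u\,\psi^1=b\ .
\]
At $r=1$ and $b=0$, the linearized problem has index $0$. It is injective by Lemma \ref{lem:hemi}. The implicit function theorem gives smooth solutions $u(r,b)$ and $\ell(r,b)$, which vanish when $b=0$. The function $\partial_bu(r,0)$ is a Jacobi field, and at $r=1$ it is a positive multiple of $\psi^1$. By Green's formula,
\[
\kappa(r)\int_{D_r}\psi^r\,\partial_bu(r,0)=-\,\partial_b\ell(r,0)\int_{\partial D_r}\partial_n\psi^r\ ,
\]
where $n$ is the outward conormal. Thus $\partial_b\ell(r,0)$ has the sign of $1-r$.

Fix a small $b_0>0$, and suppose that $\ell(r,\cdot)$ is injective on $[0,b_0]$ for all $r$ near $1$. Then $\ell(r,b_0)$ has the sign of $1-r$ for $r\ne1$. By continuity $\ell(1,b_0)=0=\ell(1,0)$, a contradiction.

There are therefore $r$, arbitrarily close to $1$, and distinct small $b,b'$ with $\ell(r,b)=\ell(r,b')$. The corresponding graphs are distinct embedded minimal disks. They have the same real analytic boundary $X(re^{iy})+\ell\,\nu(re^{iy})$, and its total curvature is less than $4\pi+\epsilon$.
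\end{proof}

\end{document}
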